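\documentclass[11pt, twoside, a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\heading}[1]{\par\vspace{1cm}\noindent\textbf{{\large #1}}\par\nopagebreak\vspace{.5cm}}

\begin{document}

\title{On the complexity of Aubry sets \\ in typical families of potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A typical H\"older potential on a subshift of finite type is maximized by a periodic orbit. In a family of potentials, however, aperiodic ground states may be unavoidable. We determine how complicated they can be. For a prevalent perturbation of any $k$-parameter family, and simultaneously for all values of the parameter, the Aubry set has at most $kn+O(\log^{10}n)$ words of length $n$. The coefficient $k$ is optimal.

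The case $k=0$ gives a new proof of the generic and prevalent periodicity theorems. For $k=1$ we obtain an Aubry-Mather alternative without any twist condition. Either all ergodic maximizing probabilities are periodic, or the Aubry set is a minimal, uniquely ergodic Cantor set with discrete spectrum. In the second case it is the image of a Sturmian subshift under a substitution, unless it contains repetitions of Liouville type.
\end{abstract}

\heading{1. Ground States in Families}

Let $\sigma:\Sigma\to\Sigma$ be a transitive one-sided subshift of finite type on the symbols $0,\dots,r-1$, where $r\ge2$, defined by a transition matrix. The distance between two sequences which first differ at the index $j$ is $\lambda^j$, with $0<\lambda<1$. We fix a H\"older exponent $\theta$, write $\rho=\lambda^\theta$, and endow $C^\theta(\Sigma)$ with the norm
$$\|A\|=\sup|A|+\sup_{n\ge0}\rho^{-n}\sup\{|A(x)-A(y)|: x_j=y_j \text{ for } j<n\}.$$
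The largest integral of $A$ against an invariant probability is denoted by $\beta_A$, and the probabilities attaining it are called maximizing.

\begin{definition}
A point $x$ is non-wandering with respect to $A$ if, for every $\epsilon>0$, there is a non-empty word $w$ such that $z=wx$ belongs to $\Sigma$ and
$$d(z,x)<\epsilon,\qquad \Big|\sum_{j<|w|}(A-\beta_A)(\sigma^jz)\Big|<\epsilon.$$
These points form the Aubry set $\Omega(A)$.
\end{definition}

This set was introduced by Contreras, Lopes and Thieullen \cite{CLT}. Garibaldi and Lopes \cite{GL} showed that it governs the calibrated sub-actions. An invariant probability is maximizing if, and only if, it is supported in $\Omega(A)$ (see \cite{CLT,Gar}).

For a single typical potential the picture is now complete. Following conjectures of Hunt and Ott \cite{HO} and of Yuan and Hunt \cite{YH}, Contreras \cite{Con} proved that the maximizing probability is generically periodic (see also \cite{HLMXZ}). Hao, Koval and Li \cite{HKL} recently proved that this property is also prevalent. Recall from \cite{HSY} that a Borel subset of a Banach space is prevalent if all its translates have full measure for some compactly supported probability. Prevalent sets are dense.

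Aubry-Mather theory, however, concerns families. Given a constraint $\varphi$ with values in $\R^k$, one maximizes $A+c\cdot\varphi$ for every $c\in\R^k$, or one maximizes $A$ under every prescribed rotation vector \cite{GL2}. The analogues of the cantori then appear at exceptional parameters, about which the periodicity theorems say nothing.

\begin{definition}
A $k$-parameter family, $k\ge0$, is a locally Lipschitz map $c\in\R^k\mapsto A_c\in C^\theta(\Sigma)$.
\end{definition}

In the classical examples with one parameter, such as those of Hubbard \cite{Hub} and Bousch \cite{Bou}, the exceptional ground states are Sturmian. The proofs rely on convexity or monotonicity. Bochi \cite{Boc} proposed that low complexity should be a general rule. Over analytic expanding circle maps, Gao and Shen \cite{GS} obtained zero entropy for analytic potentials, and Gao, Shen and Zhang \cite{GSZ} obtained periodicity at almost every parameter of generic smooth families. For Lagrangians, Bernard and Contreras \cite{BC} showed that a generic $k$-parameter family has at most $k+1$ ergodic minimizing measures at every parameter. We ask what the ground states look like at every parameter of a typical family.

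\begin{definition}
Let $X\subset\Sigma$ be a subshift, that is, a non-empty closed set with $\sigma(X)=X$. Its complexity $p(n)$ is the number of its words of length $n$. The Rauzy graph $G_n$ has these words as vertices. Each word of $X$ of length $n+1$ is an edge, going from its prefix to its suffix. The first Betti number of $G_n$ is
$$b(n)=p(n+1)-p(n)+\#\{\text{components of }G_n\}.$$
\end{definition}

We will prove that, for a prevalent $B\in C^\theta(\Sigma)$ and for every $c\in\R^k$, the Aubry set $\Omega(A_c+B)$ satisfies
$$p(n)\le kn+O(\log^{10}n),$$
and that $b(n)\le k+1$ for all but very few $n$. Thus each parameter can add one loop to the Rauzy graphs, and no more. For $k=0$ the Aubry set is a periodic orbit. For $k=1$ an aperiodic Aubry set has asymptotically the Sturmian complexity, which accounts for the role of Sturmian measures in the examples.

In section 2 we state the result and reduce it to two propositions. The first, proved in section 3, says that nearly optimal periodic orbits cannot have $k+2$ independent vectors of word frequencies. Its proof is a multiple version of the isolation lemma of Mulmuley, Vazirani and Vazirani \cite{MVV}, applied to a Hilbert brick as in Bochi and Zhang \cite{BZ}. For a single potential, the principle that competing orbits must share their word frequencies is already central in \cite{HKL}. The second proposition is purely combinatorial and occupies sections 4 and 5. Section 6 treats rotation vectors, one-parameter families, and two examples showing that the conclusions are sharp.

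\heading{2. The Complexity Bound}

Our main result is the following. The implied constants may depend on $B$ and $c$.

\begin{theorem}\label{main}
Let $\{A_c\}$ be a $k$-parameter family. There is a prevalent set $\mathcal G\subset C^\theta(\Sigma)$ such that, for every $B\in\mathcal G$ and every $c\in\R^k$, the Aubry set $\Omega(A_c+B)$ satisfies
\begin{itemize}
\item[(i)] $\#\{j\le n: b(j)>k+1\}=O(\log^8n)$;
\item[(ii)] $p(n)\le kn+O(\log^{10}n)$.
\end{itemize}
\end{theorem}

It has a topological counterpart.

\begin{theorem}\label{generic}
Let $\{A_c\}$ be a $k$-parameter family. For $B$ in a residual subset of $C^\theta(\Sigma)$ and for every $c\in\R^k$, the Aubry set $\Omega(A_c+B)$ satisfies $b(n)\le k+1$ for infinitely many $n$, and $\liminf p(n)/n\le k$.
\end{theorem}

By a \emph{cycle} we mean a finite sum $\gamma$ of counting measures on periodic orbits, repetitions being allowed. Its mass is $|\gamma|$, and $\langle F,\gamma\rangle=\int F\,d\gamma$. Note that $\langle A,\gamma\rangle\le|\gamma|\beta_A$. The \emph{$m$-count} of $\gamma$ is the integer vector $(\gamma[w])_{|w|=m}$ of the masses of the cylinders of length $m$. If $\gamma$ and $\gamma'$ have the same mass and the same $m$-count, $m\ge0$, then
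\begin{equation}\label{lip}
|\langle F,\gamma-\gamma'\rangle|\le|\gamma|\,\rho^{m}\|F\|.
\end{equation}
All paths in Rauzy graphs are directed. A closed path of length $T$ in $G_n$, $n\ge1$, spells a periodic point of $\Sigma$, and we regard it as a cycle of mass $T$.

We use the existence of H\"older sub-actions in the following form (see \cite[section 3]{GL} or \cite{Gar}). There is a constant $K$, depending only on $\Sigma$ and $\rho$, such that every $A\in C^\theta(\Sigma)$ admits $u\in C^\theta(\Sigma)$ with
$$\bar A=A+u\circ\sigma-u-\beta_A\le0,\qquad\|\bar A\|\le K\|A\|.$$

\begin{definition}
A subshift is chain recurrent if, for every $n$, every edge of $G_n$ lies on a closed path. It is a ground subshift for $A$ if, in addition, every closed path $\gamma$ of $G_n$, $n\ge1$, satisfies
$$\langle A,\gamma\rangle\ge|\gamma|\,(\beta_A-K\|A\|\rho^n).$$
\end{definition}

\begin{lemma}\label{aubry}
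A point belongs to $\Omega(A)$ if, and only if, it is a limit of points of periodic orbits $\gamma_j$ with $|\gamma_j|\beta_A-\langle A,\gamma_j\rangle\to0$. Moreover, $\Omega(A)$ is a ground subshift for $A$.
\end{lemma}

\begin{proof}
Let $t\ge1$. The points $wx$ and $x$ share their first $t$ symbols exactly when $w^\infty$ and $x$ do. In that case $wx$ is admissible exactly when $w^\infty$ is, and their Birkhoff sums of length $|w|$ differ by at most $\|A\|\rho^t/(1-\rho)$. This gives the first assertion. It follows that $\Omega(A)$ is closed and that $\sigma(\Omega(A))=\Omega(A)$. It is non-empty because it supports the maximizing probabilities.

Take $x\in\Omega(A)$ and orbits $\gamma_j$ as in the statement. All accumulation points of these orbits are in $\Omega(A)$. Hence, for fixed $n$ and large $j$, the orbit $\gamma_j$ is a closed path of $G_n$ through the edge $x_0\dots x_n$. This is chain recurrence.

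Since $\bar A\le0$ and $\langle\bar A,\gamma_j\rangle\to0$, the function $\bar A$ vanishes on $\Omega(A)$. So $\bar A\ge-K\|A\|\rho^n$ on every cylinder of length $n$ meeting $\Omega(A)$, which gives the required inequality.
\end{proof}

The next notion links the two halves of the proof.

\begin{definition}
A subshift has property $(P_k)$ if there are constants $C_0\ge1$ and $n_0$ such that, whenever
$$n\ge n_0,\qquad N\ge1,\qquad 1\le m\le n-C_0\log(nN),$$
the $m$-counts of the closed paths of $G_n$ of length at most $N$ span a space of dimension at most $k+1$.
\end{definition}

\begin{proposition}\label{prob}
Given a $k$-parameter family, there is a prevalent set $\mathcal G$ such that, for $B\in\mathcal G$ and $c\in\R^k$, every ground subshift for $A_c+B$ has property $(P_k)$.
\end{proposition}

\begin{proposition}\label{comb}
A chain recurrent subshift with property $(P_k)$ satisfies (i) and (ii).
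\end{proposition}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{generic}]
Theorem~\ref{main} follows at once from lemma~\ref{aubry} and the two propositions.

For positive integers $R$ and $M$, let $\mathcal U_{R,M}$ be the set of all $B$ with the following property: every ground subshift for $A_c+B$, with $c\in[-R,R]^k$, admits some $n\ge M$ such that $b(n)\le k+1$ and $p(n)\le(k+1/M)n$. This set contains $\mathcal G$, so it is dense.

Suppose $B_j\to B$ with $B_j\notin\mathcal U_{R,M}$, as witnessed by parameters $c_j$ and subshifts $X_j$. Along a subsequence, $c_j\to c$ and $X_j\to X$ in the Hausdorff metric. For each $n$, the graphs $G_n$ of $X_j$ and of $X$ eventually coincide. Hence $X$ is a ground subshift for $A_c+B$, and it witnesses $B\notin\mathcal U_{R,M}$. So the sets $\mathcal U_{R,M}$ are open, and their intersection is the residual set we want.
\end{proof}

\heading{3. Ties between Periodic Orbits}

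We now prove proposition~\ref{prob}. A perturbation with one random coefficient per word would have exponentially many coefficients at each length. We avoid this by grouping words according to residues.

Let $\iota(w)$ be the integer whose digits in base $r$ are the symbols of $w$. An \emph{index} is a triple $\omega=(l,q,s)$ with $l,q\ge1$ and $0\le s<q$. Put
$$\psi_\omega(x)=\begin{cases}1&\text{if }\iota(x_0\dots x_{l-1})\equiv s\pmod q,\\0&\text{otherwise,}\end{cases}\qquad a_\omega=\frac{\rho^l}{l^2q^2}.$$
Let the variables $\xi_\omega$ be independent and uniform on $[-1,1]$, and set
$$B_\xi=\sum_\omega\xi_\omega a_\omega\psi_\omega.$$
The part of this sum with given $l$ and $q$ has norm at most $3/(l^2q^2)$. So $B_\xi$ depends continuously on $\xi$, and its law $\mathbb P$ is a compactly supported probability on $C^\theta(\Sigma)$.

\begin{lemma}\label{hash}
Let $\gamma$ and $\gamma'$ be cycles of mass at most $T$ with different $l$-counts, and let $Q\ge2Tl\log_2r+2$ be an integer. Then $\langle\psi_\omega,\gamma\rangle\ne\langle\psi_\omega,\gamma'\rangle$ for some $\omega=(l,q,s)$ with $q\le Q$.
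\end{lemma}

\begin{proof}
Choose $w$ of length $l$ with $\gamma[w]\ne\gamma'[w]$. Consider the product of the numbers $|\iota(w)-\iota(w')|$, where $w'$ runs over the other words of length $l$ charged by $\gamma+\gamma'$. It is a positive integer, at most $r^{2Tl}$. As $\operatorname{lcm}(1,\dots,Q)\ge2^{Q-1}$, some $q\le Q$ does not divide it. Take $s\equiv\iota(w)\pmod q$.
\end{proof}

For $1\le m\le n$, let $E_R(n,m,N)$ be the set of all $B$ for which there exist $c\in[-R,R]^k$ and cycles $\gamma_0,\dots,\gamma_{k+1}$ of mass at most $N$, with linearly independent $m$-counts, such that
\begin{equation}\label{near}
\langle A_c+B,\gamma_i\rangle\ge|\gamma_i|\,(\beta_{A_c+B}-n\rho^n)\qquad\text{for all }i.
\end{equation}
This set is closed, since there are finitely many such cycles.

\begin{lemma}\label{isolation}
There is $C_1\ge1$, depending only on $k$, such that for every $R$ and every $B_0\in C^\theta(\Sigma)$,
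$$\mathbb P\{B: B_0+B\in E_R(n,m,N)\}=O\big((nN)^{C_1}\rho^{n-m}\big),$$
uniformly in $n$, $m$ and $N$.
\end{lemma}

\begin{proof}
We absorb $B_0$ into the family. Put $\eta=n\rho^{n-m}$. We may assume $\eta\le1$. Choose a set $\mathcal N$ of $O(\eta^{-k})$ parameters such that every $c\in[-R,R]^k$ admits $c'\in\mathcal N$ with $\|A_c-A_{c'}\|\le\eta$. Define
$$H=((k+2)N)^{k+1},\qquad T_0=(k+2)HN,$$
$$Q=\lceil2T_0n\log_2r\rceil+2,\qquad \epsilon=3T_0n^2Q^2\eta/\rho.$$

A \emph{test} consists of a parameter $c'\in\mathcal N$, distinct indices $\omega_1,\dots,\omega_{k+1}$ with $l\le m$ and $q\le Q$, and integers $T_i,h_{ij}\in[0,T_0]$, for $1\le j<i\le k+1$ and $1\le i\le k+1$ respectively, such that each of the finite sets
$$\mathcal C_i=\{\text{cycles }\gamma:\ |\gamma|=T_i,\ \langle\psi_{\omega_j},\gamma\rangle=h_{ij}\text{ for all }j<i\}$$
is non-empty. Let $g_i(t)$ be the maximum of $\langle A_{c'}+B_\xi,\gamma\rangle$ over $\mathcal C_i$, computed with $\xi_{\omega_i}$ replaced by $t\in\R$. This function is convex and piecewise affine, with slopes in $a_{\omega_i}\{0,\dots,T_0\}$. So it has at most $T_0$ corners. We call the test \emph{positive} if, for every $i$, the number $\xi_{\omega_i}$ is within $\epsilon$ of a corner of $g_i$.

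For $j<i$, a change of $\xi_{\omega_j}$ only adds a constant to $g_i$. Thus the corners of $g_i$ do not depend on $\xi_{\omega_1},\dots,\xi_{\omega_i}$. Integrating first in $\xi_{\omega_1}$, then in $\xi_{\omega_2}$, and so on, we see that a given test is positive with probability at most $(T_0\epsilon)^{k+1}$. Both $T_0\epsilon/\eta$ and the number of tests with given $c'$ are bounded by a polynomial in $nN$, of degree depending only on $k$. The probability that some test is positive is therefore at most such a polynomial times $\eta^{-k}\eta^{k+1}$. It remains to show that $B_\xi\in E_R(n,m,N)$ makes some test positive.

Let $c,\gamma_0,\dots,\gamma_{k+1}$ be as in \eqref{near}, with $B=B_\xi$, and let $c'\in\mathcal N$ correspond to $c$. Suppose $\omega_1,\dots,\omega_{i-1}$ have been chosen, where $1\le i\le k+1$. There are $(H+1)^{k+2}$ combinations $\sum t_j\gamma_j$ with integer coefficients $0\le t_j\le H$. On them, the mass and the integrals of $\psi_{\omega_1},\dots,\psi_{\omega_{i-1}}$ take at most $(T_0+1)^{k+1}\le H(H+1)^{k+1}$ joint values. So two different combinations $\gamma'$ and $\gamma''$ have the same values, which we take as $T_i$ and $h_{ij}$. By linear independence, their $m$-counts are different.

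Let $\gamma^*$ maximize $\langle A_{c'}+B_\xi,\cdot\rangle$ on $\mathcal C_i$. One of the two combinations, say $\gamma'$, has an $m$-count different from that of $\gamma^*$. Let $l\le m$ be the least length at which their counts differ. From \eqref{near} and \eqref{lip} we get
$$0\le\langle A_{c'}+B_\xi,\gamma^*-\gamma'\rangle\le T_0n\rho^n+T_0\rho^{l-1}\eta\le2T_0\rho^{l-1}\eta.$$
Lemma~\ref{hash} provides an index $\omega_i=(l,q,s)$, with $q\le Q$, which distinguishes $\gamma^*$ from $\gamma'$. It is a new index, since both cycles are in $\mathcal C_i$.

As functions of $\xi_{\omega_i}$, the values of $\gamma^*$ and $\gamma'$ have slopes differing by at least $a_{\omega_i}$, and $a_{\omega_i}\epsilon\ge3T_0\rho^{l-1}\eta$. So $\gamma'$ overtakes $\gamma^*$ when $\xi_{\omega_i}$ is moved by $\epsilon$ in the suitable direction. Hence $g_i$ has a corner within $\epsilon$ of $\xi_{\omega_i}$. After $k+1$ steps we have a positive test.
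\end{proof}

\begin{proof}[Proof of Proposition~\ref{prob}]
Choose $C_0\ge1$ with $C_0\log(1/\rho)\ge C_1+3$. Let $\mathcal G$ be the Borel set of all $B$ which, for each integer $R$, belong to only finitely many of the sets $E_R(n,m,N)$ with $m\le n-C_0\log(nN)$. For these triples the bound of lemma~\ref{isolation} is $O((nN)^{-3})$, which is summable over $n$, $N$ and $m\le n$. By the Borel-Cantelli lemma, $\mathcal G$ is prevalent.

Take $B\in\mathcal G$ and a ground subshift for $A_c+B$. Once $n\ge K\|A_c+B\|$, all closed paths of $G_n$ satisfy \eqref{near}. Property $(P_k)$ follows.
\end{proof}

\heading{4. Entropy and Branching}

In this section and the next, $X$ is a chain recurrent subshift with property $(P_k)$. All words are words of $X$, and implied constants may depend on $X$. We improve the bound on $p(n)$ in several steps. The first adapts a counting argument of Bressaud and Quas \cite{BQ}, whose closing lemma was applied to the entropy of maximizing probabilities by Morris \cite{Mor}.

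\begin{lemma}\label{entropy}
The topological entropy $h=\lim\frac1n\log p(n)$ is zero.
\end{lemma}

\begin{proof}
Fix $0<\epsilon<1/(2C_0)$. For large $n$, put $\ell=\lceil e^{\epsilon n}\rceil$ and $m=\lceil n/2\rceil$. Call a closed path of $G_n$ short if its length is at most $2n\ell$. By $(P_k)$, the $m$-counts of the short closed paths are spanned by those of at most $k+1$ of them. So at most $2(k+1)n\ell$ words of length $m$ occur in short closed paths. Call a vertex of $G_n$ poor if it lies on a short closed path, and rich otherwise. The number of poor vertices is at most
$$V=2(k+1)n\ell\,p(n-m).$$

Cut a word of length $\ell n$ into $\ell$ blocks of length $n$. Its rich blocks are distinct, since a repetition would give a short closed path. For the same reason, two rich blocks cannot occur in opposite orders in two such words. The word is therefore determined by the positions of its rich blocks, the \emph{set} of its rich blocks, and the list of its poor blocks. There are at most $p(n)^j/j!\le e^\ell(p(n)/\ell)^j$ sets of $j$ blocks. Hence
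$$e^{h\ell n}\le p(\ell n)\le(2e)^\ell\max\{p(n)/\ell,\,V\}^\ell.$$
Letting $n\to\infty$ gives $h\le\max\{h-\epsilon,\ \epsilon+h/2\}$. So $h\le2\epsilon$.
\end{proof}

Let $Z_n$ be the space of circulations on $G_n$, that is, of real functions on the edges with equal incoming and outgoing sums at each vertex. Its dimension is $b(n)$. By chain recurrence, each component of $G_n$ is strongly connected, and $Z_n$ is spanned by the simple closed paths. These have length at most $p(n)$.

For $m\le n+1$, the $m$-count of any path records how many of its edges begin with each word of length $m$. This agrees with the previous definition for closed paths and extends linearly to $Z_n$. Let $Z_{n,m}$ be the image of $Z_n$. Property $(P_k)$ gives
\begin{equation}\label{rank0}
\dim Z_{n,m}\le k+1\qquad\text{if }n\ge n_0\text{ and }m\le n-C_0\log(np(n)).
\end{equation}
The $m$-counts of all paths with given endpoints lie in one translate of $Z_{n,m}$. When \eqref{rank0} applies, they are therefore distinguished by at most $k+1$ of their coordinates.

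\begin{lemma}\label{third}
We have $\log p(n)=O(n^{1/3})$.
\end{lemma}

\begin{proof}
By lemma~\ref{entropy}, \eqref{rank0} applies with $m=\lceil n/2\rceil$ for large $n$. A word of length $8n$ is a path with $7n$ edges in $G_n$. Given its endpoints, there are at most $(7n+1)^{k+1}$ possibilities for its $m$-count. Its first $7n$ letters are covered by at most $14$ words of length $m$, each of which is among the at most $7n$ words charged by this count. Thus
$$p(8n)\le p(n)^2(7n+1)^{k+15}.$$
Iteration gives $\log p(8^jn_1)=O(2^j)$ for a fixed large $n_1$, and $p$ is non-decreasing.
\end{proof}

From now on $n$ is large, and we put
$$L=L(n)=\lceil C_0\log(4n\,p(4n))\rceil=O(n^{1/3}).$$
Then
\begin{equation}\label{rank}
\dim Z_{j,j-L}\le k+1\qquad\text{for }n/4\le j\le4n.
\end{equation}

We will twice use an elementary fact about periods.
\begin{itemize}
\item[$(*)$] Given a word $v$, there is at most one letter $a$ such that $av$ has a period at most $|v|/2$. The same holds for $va$.
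\end{itemize}
Indeed, if $av$ has period $q$ and $a'v$ has period $q'$, and $v=v_1v_2\dots$, then $a=v_q=v_{q+q'}=v_{q'}=a'$.

The next lemma is the main combinatorial step. It converts the linear constraint \eqref{rank} into a bound on the number of continuations of a word.

\begin{lemma}\label{extensions}
A word of length $n-2L$ has $O(L)$ extensions by $2L$ letters to the right.
\end{lemma}

\begin{proof}
Say that a word has a periodic ending if its suffix of length $\lfloor n/4\rfloor$ has a period at most $2L$. We claim that a word $w$ with $n/2\le|w|\le n$ and without periodic ending has at most $k+1$ extensions by $2L$ letters.

Suppose that $wv_0,\dots,wv_{k+1}$ are different such extensions. They are paths of $G_{|w|}$ starting at $w$. By strong connectivity, they all lie on one closed path $\gamma$, of length $P\le(k+2)(2L+p(n))$. Let $N_i(t)$ be the number of occurrences in $\gamma$, per period, of the suffix of length $t$ of $wv_i$. This is a non-increasing function of $t$, with values in $[1,P]$.

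Consider the lengths $t_a=|w|+2L-3La$, for $a=0,1,\dots$ The product $\prod_iN_i(t_a)$ can double at most $(k+2)\log_2P=O(L)$ times. So there is $a=O(L)$ such that
\begin{equation}\label{double}
N_i(t_{a+1})<2N_i(t_a)\qquad\text{for all }i.
\end{equation}
Put $j=|w|-3La$. Since $L^2=o(n)$, we have $j\ge n/4$. Let $u$ be the suffix of $w$ of length $j$, and $e_i$ the suffix of $uv_i$ of length $j-L$. Then $|uv_i|=t_a$ and $|e_i|=t_{a+1}$.

Regard $\gamma$ as a closed path of $G_j$, and cut it at its visits to the vertex $u$. Each piece is a closed path. Its length exceeds $2L$, because $u$ has no period at most $2L$. Let $\gamma_i$ be the sum of the pieces whose first $2L$ steps append the word $v_i$ to $u$. There are $N_i(t_a)$ such pieces, and each of them contains $e_i$. By \eqref{double},
$$\sum_{i'}\gamma_{i'}[e_i]\le N_i(t_{a+1})<2N_i(t_a)\le2\gamma_i[e_i].$$
The matrix $(\gamma_{i'}[e_i])$ is thus strictly diagonally dominant, and so invertible. This gives $\dim Z_{j,j-L}\ge k+2$, contradicting \eqref{rank}. The claim is proved.

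Now let $w$ have length $n-2L$ and a periodic ending, and extend it letter by letter. By $(*)$, at each step at most one letter keeps the ending periodic. So there are at most $2Lr$ ways of losing the periodic ending for the first time. By the claim, each of them can be completed in at most $k+1$ ways. Altogether there are at most $1+2Lr(k+1)$ extensions.
\end{proof}

Put $s(n)=p(n+1)-p(n)$. This is the sum over the vertices of $G_n$ of the out-degree minus one, and also of the in-degree minus one. All these terms are non-negative.

\begin{lemma}\label{branching}
We have $L=O(\log n)$, $s(n)=O(\log^2n)$ and $p(n)=O(n\log^2n)$.
\end{lemma}

\begin{proof}
Let $m=n-2L$. By \eqref{rank}, there is a set $F$ of at most $k+1$ words of length $m$ such that no non-zero element of $Z_{n-L,m}$ vanishes on $F$. Mark the vertices of $G_{n-L}$ and of $G_n$ which begin with a word of $F$. Then every closed path of $G_{n-L}$ meets a marked vertex. Taking prefixes, we see that the same holds in $G_n$. By lemma~\ref{extensions}, $G_n$ has $O(L)$ marked vertices.

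An excursion is a path of $G_n$ of positive length whose endpoints are marked and whose other vertices are not. By taking prefixes it projects to a path of $G_{n-L}$, whose interior lies in the acyclic graph of unmarked vertices. Consequently, the $(n-L)$-count of an excursion has all its entries in $\{0,1\}$. Moreover, this count and the endpoints determine the excursion, since a path in an acyclic graph is determined by its set of vertices. By \eqref{rank}, at most $2^{k+1}$ excursions have given endpoints. So there are $O(L^2)$ excursions.

The initial segments of excursions form a finite forest, whose leaves are the excursions. By chain recurrence, every vertex of $G_n$ is the endpoint of some segment which is not a leaf, and the number of children of this segment is the out-degree of the vertex. So the forest has at least $s(n)$ leaves, and $s(n)=O(L^2)$.

This first gives $p(n)=O(n^{5/3})$. The definition of $L$ then yields $L=O(\log n)$, and the other two estimates follow.
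\end{proof}

\heading{5. The Sharp Coefficient}

We know that $Z_j$ has small image at length $j-L$, and we want to know that $Z_j$ itself is small. The obstruction is described by extension graphs, in the spirit of Cassaigne's theory of bispecial words \cite{Cas1}.

\begin{definition}
The extension graph of a word $w$ is the bipartite graph whose left vertices are the letters $a$ such that $aw$ is a word of $X$, whose right vertices are the letters $d$ such that $wd$ is a word of $X$, and whose edges are the words $awd$ of $X$. We say that $w$ is split if this graph is disconnected, and crossed if it contains a cycle of length four.
\end{definition}

\begin{lemma}\label{lift}
If no word of length $j$ is split, then $Z_{j+1,j+1}=Z_j$.
\end{lemma}

\begin{proof}
Let $z\in Z_j$. For each $w$ of length $j$ we have $\sum_az(aw)=\sum_dz(wd)$. On a connected bipartite graph, this is the only condition needed to solve the real linear system
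$$\sum_dz'(awd)=z(aw),\qquad\sum_az'(awd)=z(wd).$$
(Use a spanning tree and remove its leaves one at a time.) The resulting function $z'$ is a circulation on $G_{j+1}$ with $(j+1)$-count $z$. The opposite inclusion is clear.
\end{proof}

\begin{lemma}\label{split}
The number of split words with length in $[n,2n]$ is $O(\log^6n)$.
\end{lemma}

\begin{proof}
We first count crossed words $w$ with length in $[n,2n]$. Let $w'$ and $w''$ be the prefix and the suffix of $w$ of length $n$. By $(*)$, we can select an edge $awd$ of the four-cycle such that neither $aw'$ nor $w''d$ has a period at most $n/4$. The word $aw'$ is an edge of $G_n$ entering a vertex of in-degree at least two, and there are at most $2s(n)$ such edges. Similarly, there are at most $2s(n)$ possibilities for $w''d$.

A word of length $n+1$ with no period at most $n/4$ occurs at most $12$ times in a word of length $4n$. An occurrence of $awd$ is determined by its first and last positions. So a word of length $4n$ contains at most $(24s(n))^2$ occurrences of selected words. On the other hand, each selected word occurs at each of the positions $0,\dots,n-1$ in some word of length $4n$. Therefore the number of crossed words is at most
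$$(24s(n))^2\,p(4n)/n=O(\log^6n).$$

For letters $a\ne a'$, the words $v$ such that $av$ and $a'v$ are both words of $X$ form a tree under the prefix order. This tree has at most $s(n)$ nodes of depth $n$, and every node with two or more children is crossed. Hence it has $O(\log^6n)$ leaves with depth in $[n,2n]$. Finally, a split word $w$ is a leaf of one of these trees: take $a$ and $a'$ in different components of its extension graph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{comb}]
Let $n\le j\le3n/2$. If no split word has length in $[j,j+L]$, then repeated use of lemma~\ref{lift} gives $Z_j=Z_{j+L+1,\,j+1}$. In that case $b(j)\le k+1$, by \eqref{rank}. By lemmas~\ref{branching} and~\ref{split}, this holds for all but $O(\log^7n)$ values of $j$ in $[n,3n/2]$. Summing over a geometric sequence of such intervals, we obtain (i).

If $b(j)\le k+1$, then $s(j)\le k$. For the remaining $j\le n$ we have $s(j)=O(\log^2n)$. Since $p(n)=p(1)+\sum_{1\le j<n}s(j)$, we obtain (ii).
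\end{proof}

\heading{6. Rotation Vectors and Sturmian Ground States}

We begin with two immediate consequences of the bound on the Betti numbers. The first contains the periodicity statements of \cite{Con} and \cite{HKL} for transitive subshifts of finite type, and the analogue of the theorem of \cite{BC}.

\begin{corollary}\label{finite}
For $B$ as in theorem~\ref{main} or theorem~\ref{generic}, and for every $c$, the potential $A_c+B$ has at most $k+1$ ergodic maximizing probabilities. If $k=0$, its Aubry set is a single periodic orbit.
\end{corollary}

\begin{proof}
An invariant probability on the Aubry set defines a circulation on each $G_n$. Finitely many distinct ergodic probabilities are linearly independent, so their circulations are independent for large $n$. This gives the bound. If $b(n)=1$, then by chain recurrence $G_n$ is a single simple closed path.
\end{proof}

The second concerns the relative maximization problem of \cite{GL2}.

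\begin{corollary}
Let $\varphi:\Sigma\to\R^k$ be $\theta$-H\"older. For a prevalent $B\in C^\theta(\Sigma)$, the following holds for every $h$ in the relative interior of the rotation set of $\varphi$. The invariant probabilities which maximize $\int B\,d\mu$ under the constraint $\int\varphi\,d\mu=h$ are all supported in one subshift with $p(n)\le kn+O(\log^{10}n)$.
\end{corollary}

\begin{proof}
The constrained maximum is a concave function of $h$, so it has a supergradient $-c$ at $h$. The probabilities in question are then maximizing for $c\cdot\varphi+B$. Apply theorem~\ref{main} to $A_c=c\cdot\varphi$.
\end{proof}

For one parameter we can say much more. We use four known results on subshifts of low complexity, applied to natural extensions.
\begin{itemize}
\item[(a)] The orbit closure of a sequence which is not eventually periodic in both directions is minimal if $\limsup p(n)/n<3/2$ \cite{OP}.
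\item[(b)] A minimal subshift with $\limsup p(n)/n<3$ is uniquely ergodic \cite{Bos}.
\item[(c)] An infinite minimal subshift with $\limsup p(n)/n<4/3$ has measurable discrete spectrum \cite{CP}.
\item[(d)] A minimal subshift for which $p(n)-n$ is eventually constant is generated by the image of a Sturmian sequence under a substitution \cite{Cas2}.
\end{itemize}

\begin{theorem}\label{one}
Let $\{A_c\}$ be a one-parameter family and $B\in\mathcal G$. For every $c\in\R$, one of the following holds.
\begin{itemize}
\item[(1)] The ergodic maximizing probabilities of $A_c+B$ are periodic, and there are at most two of them.
\item[(2)] The set $\Omega(A_c+B)$ is infinite, minimal and uniquely ergodic, has discrete spectrum, and satisfies $p(n)=n+O(\log^{10}n)$.
\end{itemize}
In case (2), either $\Omega(A_c+B)$ is generated by the image of a Sturmian sequence under a substitution, or it contains, for infinitely many $j$, a word of length $j$ with period $O(\log^8j)$.
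\end{theorem}

\begin{proof}
Write $X=\Omega(A_c+B)$. If (1) fails, then by corollary~\ref{finite} there is a non-periodic ergodic maximizing probability. Its support $Y\subset X$ is infinite, so the Rauzy graphs of $Y$ have Betti number at least two. Whenever $b(n)\le2$, the graphs $G_n$ of $X$ and of $Y$ therefore have the same circulations. By chain recurrence they have the same edges. This happens for infinitely many $n$, so $X=Y$. In particular $s(n)\ge1$ for all $n$. Now (2) follows from theorem~\ref{main} and from (a), (b) and (c), where (a) is applied to a typical point.

If $s(n)=1$ for all large $n$, we apply (d). Otherwise, by (i), there are infinitely many $j$ with $s(j)=1$ and $s(j+1)\ge2$. For such $j$, the graph $G_j$ has exactly one vertex $w$ of out-degree two. A word of length $j+1$ with two right extensions must end in $w$. Since $s(j+1)\ge2$, the word $w$ has two left extensions $aw$ and $a'w$, and each of them has two right extensions. So $G_j$ consists of two loops based at $w$.

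Let $q$ be the length of the shorter loop. For $1\le t\le q$, each of $aw$ and $a'w$ has a unique left extension to length $j+t$, obtained by following its loop backwards. These two words still have two right extensions each. Hence $s(j+t)\ge2$ and $b(j+t)\ge3$ for $1\le t\le q$. As $q\le p(j+1)=O(j)$, assertion (i) gives $q=O(\log^8j)$. Finally, $q$ is a period of $w$.
\end{proof}

Our first example shows that neither $k+1$ in (i) nor $k$ in (ii) can be lowered, even on an open set of perturbations.

\begin{proposition}
Let $k\ge1$ and $\Sigma=\{0,\dots,k\}^{\mathbb N}$. There is a $k$-parameter family such that every $B$ with $\|B\|\le(1-\rho)/2$ admits a parameter $c$ for which $\Omega(A_c+B)$ has $p(n)\ge kn+1$ and $b(n)\ge k+1$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Put $D(x)=\rho^t$ if $x_0\ne0$ and $t\ge1$ is the first positive index with $x_t\ne0$. Put $D(x)=0$ in all other cases. Let $A_c(x)=c_{x_0}-D(x)$, with the convention $c_0=0$. Given $B$, choose
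$$c_i=-\sum_{t\ge0}\big[B(0^ti0^\infty)-B(0^\infty)\big],\qquad1\le i\le k.$$
Let $\gamma$ be a periodic orbit other than $0^\infty$, and let $d_1,d_2,\dots$ be the distances between its consecutive non-zero symbols in one period. Group each such symbol $i$, say the $l$-th, with the zeros preceding it. The sum of $B-B(0^\infty)$ over this group differs from $-c_i$ by at most $\|B\|(\rho^{d_{l-1}}+\rho^{d_l})/(1-\rho)$. Hence
$$-2\sum_l\rho^{d_l}\le\langle A_c+B-B(0^\infty),\gamma\rangle\le0.$$
Since periodic probabilities are dense, $\beta_{A_c+B}=B(0^\infty)$. Apply lemma~\ref{aubry} to the orbits of $(0^{d-1}i)^\infty$ as $d\to\infty$. It shows that the Aubry set contains $0^\infty$ and all the points $0^ti0^\infty$. So $G_n$ contains $k+1$ loops based at $0^n$, with $kn+1$ vertices in total.
\end{proof}

The second example shows that case (2) of theorem~\ref{one} cannot be removed by perturbation. It is a robust form of the classical convexity argument (compare \cite{Hub}).

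\begin{proposition}
Let $\Sigma=\{0,1\}^{\mathbb N}$, $\rho\le1/4$ and $A_c(x)=cx_0-\sum_{j\ge1}\rho^jx_0x_j$. If $\|B\|<1/12$, then every Sturmian subshift of irrational slope equals $\Omega(A_c+B)$ for some $c$.
\end{proposition}

\begin{proof}
Write $A=A_c+B$. Suppose that two points $x$ and $x'$ of the natural extension of $\Omega(A)$ read $0w0$ and $1w1$ at the positions $0,\dots,t$. Exchange their coordinates of positive index, obtaining $y$ and $y'$. Since $\bar A\le0$, with equality on $\Omega(A)$,
$$\sum_{i\le0}\big[\bar A(\sigma^iy)+\bar A(\sigma^iy')-\bar A(\sigma^ix)-\bar A(\sigma^ix')\big]\le0.$$
The coboundary and the term $cx_0$ contribute nothing to this sum. The pair interaction contributes
$$\sum_{i\le0,\ j\ge t}\rho^{j-i}(x_i-x'_i)(x_j-x'_j)\ge\rho^t\big(2-(1-\rho)^{-2}\big)\ge\tfrac29\rho^t.$$
The contribution of $B$ has modulus at most $2\|B\|\rho^t/(1-\rho)<\frac29\rho^t$. This is a contradiction.

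So the language of $\Omega(A)$ is balanced \cite[Proposition 2.1.3]{Lot}, and all maximizing probabilities give the same frequency to the symbol $1$. The convex function $c\mapsto\beta_{A_c+B}$ is then differentiable, and its derivative is this frequency. The derivative is continuous, with limits $0$ and $1$ at $-\infty$ and $+\infty$, so it takes every irrational value in $(0,1)$. A balanced subshift of irrational slope is the Sturmian subshift of that slope \cite[chapter 2]{Lot}.
\end{proof}

We have not tried to optimize the powers of the logarithm. We do not know whether the error term in theorem~\ref{main} can be made bounded, nor whether the last alternative of theorem~\ref{one} produces non-Sturmian ground states in typical families. It would also be interesting to find the corresponding statement for smooth potentials and for Tonelli Lagrangians.

\end{document}
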